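\documentclass{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dl}{\underline{d}_w}
\newcommand{\du}{\overline{d}_w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Walk dimensions of metric measure spaces and Mosco limits of weighted Korevaar-Schoen energies}
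\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Korevaar-Schoen energies of a compact doubling metric measure space $(X,d,\mu)$ define two critical exponents $\dl\le\du$, one through capacities and one through Poincar\'e inequalities. We prove that they are exactly the best lower and upper space-time scaling exponents of $\mu$-symmetric diffusions satisfying a parabolic Harnack inequality. For any $\beta_1<\dl$ and $\beta_2>\du$, such a diffusion with scaling between $\beta_1$ and $\beta_2$ is obtained from a Mosco limit of weighted Korevaar-Schoen energies. No self-similarity, no weak monotonicity and no estimate at a critical exponent is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Given a metric measure space $(X,d,\mu)$, Sturm~\cite{Stu98} asked how a $\mu$-symmetric diffusion can be built from $d$ and $\mu$. The scheme he proposed, developed with Kumagai in~\cite{KS05}, is to take variational limits of the Korevaar-Schoen energies~\cite{KS93}
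\begin{equation}\label{E:intro}
\frac{1}{h(r)}\int_X\fint_{B(x,r)}|f(x)-f(y)|^2\,d\mu(y)\,d\mu(x),\qquad r\to0 .
\end{equation}
Subsequential limits always exist. The difficulty is to know whether they describe a reasonable diffusion, and at which speed that diffusion moves.

\medskip

Alonso Ruiz and Baudoin~\cite{AB23} obtained a strongly local regular Dirichlet form as a Mosco limit of~\eqref{E:intro}, with $h(r)=r^{d_w}$, from a Poincar\'e inequality and a controlled cutoff condition. These two hypotheses have to hold with the \emph{same} exponent $d_w$ and with constants that do not depend on the scale. An exact matching of this kind also underlies the constructions of Kusuoka and Zhou~\cite{KZ92}, Kigami's theory of conductive homogeneity~\cite{Kig23}, and the works~\cite{BLS23,KSh24,MS23}. It is hard to verify without symmetry, and the standard construction can fail even on self-similar sets~\cite{CQ23,GL17}. For a Dirichlet form that is already given, Eriksson-Bique~\cite{EB26} has recently proved that matching Poincar\'e and capacity bounds are equivalent, under volume doubling, to the parabolic Harnack inequality.

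\medskip

Our purpose is to remove the matching hypothesis. On every doubling space the capacity bound for~\eqref{E:intro} holds up to a critical exponent $\dl$, and the Poincar\'e inequality holds beyond a critical exponent $\du\ge\dl$. Consider a $\mu$-symmetric diffusion satisfying the parabolic Harnack inequality, and let $\Psi(x,r)$ be the time it needs to cross $B(x,r)$. Theorems~\ref{T:main} and~\ref{T:converse} say that
\[
\Big(\frac Rr\Big)^{\beta_1}\lesssim\frac{\Psi(x,R)}{\Psi(x,r)}\lesssim\Big(\frac Rr\Big)^{\beta_2},\qquad r\le R,
\]
is achieved by some such diffusion whenever $\beta_1<\dl$ and $\beta_2>\du$, and by none when $\beta_1>\dl$ or $\beta_2<\du$. The metric and the measure are both prescribed. In particular, the mere equality $\dl=\du$ produces sub-Gaussian heat kernel estimates for $\mu$, after a change of metric whose H\"older exponents are as close to $1$ as we wish (Corollary~\ref{C:HKE}).

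\medskip

No choice of $h$ in~\eqref{E:intro} can give this result, see Remark~\ref{R:example}. We replace $1/h(r)$ by a weight depending on $x$, which is chosen one scale at a time, from the smallest to the largest. At each scale the weight turns the space into an electrical circuit, with highly conducting hubs, an almost insulating background, and resistors that join only two hubs each. A resistor with two terminals is described by one number, so it can be tuned, and this prevents errors from accumulating over the scales. Realizing a critical exponent up to $\eps$ by multiscale weights is an idea from the theory of doubling measures and of conformal dimension, see Vol'berg and Konyagin~\cite{VK87}, Keith and Laakso~\cite{KL04}, and Carrasco Piaggio~\cite{CP13}. Position-dependent scale functions and the associated change of metric come from Barlow and Murugan~\cite{BM18}.

\medskip

Section~\ref{S:setup} fixes the setting. Section~\ref{S:main} states Theorem~\ref{T:main} and proves it in several steps: the circuits are built in Subsection~\ref{SS:circuit}, the weights in Subsection~\ref{SS:step}, and the limit form is studied in Subsections~\ref{SS:Mosco} to~\ref{SS:local}. Section~\ref{S:converse} contains the converse and the heat kernel estimates.

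\medskip

\textbf{Notation:} We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. The average of $f$ over $B$ with respect to $\mu$ is $f_B$. For a probability measure $m$ we write $m(f)=\int f\,dm$, and $\Var_mf$ for the variance.

\section{Definitions and setup}\label{S:setup}

\subsection{Metric measure space}

Throughout, $(X,d)$ is a compact metric space of diameter $1$ and $\mu$ is a nonzero finite Borel measure which is doubling. Thus there is $Q\ge1$ with
\[
\mu(B(x,R))\lesssim(R/r)^Q\mu(B(x,r)),\qquad x\in X,\ 0<r\le R .
\]
We say that $X$ has \emph{bounded turning} if, for some $\lambda\ge1$, any two points $x,y$ are joined by a path of diameter at most $\lambda d(x,y)$. The path need not be rectifiable.

For each scale $s\in(0,1]$ we fix a maximal $s$-separated set $(y_p)$ and a Borel partition of $X$ into cells $Y_p$ with $B(y_p,s/2)\subset Y_p\subset B(y_p,s)$. Put $\mu_p=\mu(Y_p)$, and write $p\sim q$ if $d(y_p,y_q)\le3s$. This defines a graph of bounded degree. For a set $A$ of indices, $A^{[n]}$ is its $n$-neighborhood in the graph distance $d_G$, and $\widehat A=\bigcup_{p\in A}Y_p$. For a function $u$ on the indices, let
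\[
|\nabla u|_p=\max_{q\sim p}|u_q-u_p| .
\]
When a second, larger scale $r$ is present, we denote its net by $(x_i)$, its cells by $X_i$ and their measures by $\mu_i$.

\subsection{Dirichlet forms}

We follow the terminology of~\cite{FOT11} and write $\E(f)=\E(f,f)$. If $(\E,\F)$ is a strongly local regular Dirichlet form on $L^2(X,\mu)$, the energy measure $\Gamma(f)$ of a bounded $f\in\F$ is given by
\begin{equation}\label{E:Gamma}
\int_X\phi\,d\Gamma(f)=\E(\phi f,f)-\tfrac12\E(\phi,f^2),\qquad\phi\in\F\cap C(X).
\end{equation}
It extends to all $f\in\F$ by continuity.

\begin{defn}
Let $0<\beta_1\le\beta_2<\infty$. A function $\Psi\colon X\times(0,\infty)\to(0,\infty)$ is a \emph{scale function with exponents} $(\beta_1,\beta_2)$ if
\begin{equation}\label{E:scale}
\Big(\frac Rr\Big)^{\beta_1}\lesssim\frac{\Psi(x,R)}{\Psi(y,r)}\lesssim\Big(\frac Rr\Big)^{\beta_2}\qquad\text{whenever }r\le R\text{ and }d(x,y)\le R .
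\end{equation}
A strongly local regular Dirichlet form $(\E,\F)$ on $L^2(X,\mu)$ is a \emph{Harnack form with exponents} $(\beta_1,\beta_2)$ if, for some such $\Psi$ and some $\Lambda\ge1$, every ball $B=B(x,R)$ satisfies
\begin{equation}\label{E:PI}
\int_B|f-f_B|^2d\mu\lesssim\Psi(x,R)\,\Gamma(f)(B(x,\Lambda R)),\qquad f\in\F,
\end{equation}
and admits $\zeta\in\F\cap C(X)$ with $0\le\zeta\le1$ and
\begin{equation}\label{E:Cap}
\zeta=1\text{ on }B,\qquad\zeta=0\text{ outside }B(x,2R),\qquad\E(\zeta)\lesssim\mu(B)/\Psi(x,R).
\end{equation}
\end{defn}

The name is justified by the following theorem, together with the change of metric in Subsection~\ref{SS:HKE}. We use the theorem only there.

\begin{thm}[{\cite[Theorem 1.1]{EB26}}]\label{T:EB}
Let $(\E,\F)$ be a strongly local regular Dirichlet form on $L^2(X,\mu)$, with $\mu$ doubling, and let $\beta\ge2$. Then \eqref{E:PI} and~\eqref{E:Cap} with $\Psi(x,r)=r^\beta$ are together equivalent to the parabolic Harnack inequality with space-time scaling $r^\beta$. They are also equivalent to the existence of a heat kernel such that
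\begin{equation}\label{E:HKE}
\frac{c\,\mathbf 1_{\{d(x,y)\le ct^{1/\beta}\}}}{\mu(B(x,t^{1/\beta}))}\le p_t(x,y)\le\frac{C}{\mu(B(x,t^{1/\beta}))}\exp\bigg(-c\Big(\frac{d(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\bigg)
\end{equation}
for all $t>0$ and almost all $x,y$.
\end{thm}

\subsection{\texorpdfstring{$\Gamma$}{Gamma}-convergence and Mosco convergence}\label{SS:Gamma}

Forms $\E_N$ on $L^2(X,\mu)$ \emph{$\Gamma$-converge} to $\E$ if $\E(f)\le\liminf\E_N(f_N)$ whenever $f_N\to f$ in $L^2$, and if every $f$ has a \emph{recovery sequence}, that is, $f_N\to f$ with $\E_N(f_N)\to\E(f)$. They \emph{Mosco converge} if the first condition also holds for weakly convergent sequences.

Every sequence of Dirichlet forms has a $\Gamma$-convergent subsequence. The limit is a closed Markovian quadratic form, whose domain $\F=\{\E<\infty\}$ need not be dense~\cite{DM93,Mos94}. If $(f_N)$ is a recovery sequence for $f\in\F$, and $g_N\to g$ with $\sup_N\E_N(g_N)<\infty$, then
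\begin{equation}\label{E:bilinear}
\E_N(f_N,g_N)\to\E(f,g).
\end{equation}
To see this, expand $\E(f+tg)\le\liminf\E_N(f_N+tg_N)$ and let $t\to0^\pm$.

\section{Harnack forms on doubling spaces as Mosco limits of weighted Korevaar-Schoen energies}\label{S:main}

\subsection{Lower and upper walk dimensions}

For a Borel set $U$ and $f\in L^2(X,\mu)$ let
\[
J_U(f,r)=\int_U\fint_{B(x,r)}|f(x)-f(y)|^2\,d\mu(y)\,d\mu(x).
\]

\begin{defn}
Condition $({\rm cap}_\beta)$ holds if for all $x\in X$ and $0<r\le R$ there is a Borel function $\chi\colon X\to[0,1]$, equal to $1$ on $B(x,R)$ and to $0$ outside $B(x,2R)$, with
\[
J_X(\chi,r)\lesssim(r/R)^\beta\mu(B(x,R)).
\]
Condition $({\rm pi}_\beta)$ holds if there is $\lambda\ge1$ such that, for all $x\in X$, $0<r\le R$ and $f\in L^2(X,\mu)$,
\[
\int_{B(x,R)}|f-f_{B(x,R)}|^2d\mu\lesssim(R/r)^\beta J_{B(x,\lambda R)}(f,r).
\]
The \emph{lower} and \emph{upper walk dimensions} of $(X,d,\mu)$ are
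\[
\dl=\sup\{\beta:({\rm cap}_\beta)\text{ holds}\},\qquad\du=\inf\{\beta:({\rm pi}_\beta)\text{ holds}\}.
\]
\end{defn}

These conditions are two-scale versions of the hypotheses of~\cite{AB23}. The best constants in them play the role of the conductance and Poincar\'e constants of~\cite{KZ92,Kig23}.

We record two discrete inequalities at scale $s$, for a ball $B=B(x,R)$ with $R\ge2s$. Let $\pi_B$ be the probability measure on $\{p:y_p\in B\}$ proportional to $\mu_p$. Applying $({\rm pi}_\beta)$ on $B(x,2R)$ to $\sum_pu_p\mathbf 1_{Y_p}$ gives
\begin{equation}\label{E:dPI}
\mu(B)\Var_{\pi_B}u\lesssim(R/s)^\beta\sum_{y_p\in B(x,3\lambda R)}\mu_p|\nabla u|_p^2 .
\end{equation}
If $X$ has bounded turning with constant $\lambda$, any two net points in $B$ are joined in the graph within $B(x,4\lambda R)$. The Cauchy-Schwarz inequality and doubling then give
\begin{equation}\label{E:crude}
\mu(B)\max_{y_p,y_q\in B}|u_p-u_q|^2\lesssim(R/s)^{2Q}\sum_{y_p\in B(x,4\lambda R)}\mu_p|\nabla u|_p^2 .
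\end{equation}
Also, the cell averages $u_p=f_{Y_p}$ of any $f\in L^2$ satisfy
\begin{equation}\label{E:averages}
\mu_p|\nabla u|_p^2+\int_{Y_p}|f-u_p|^2d\mu\lesssim J_{Y_p}(f,5s).
\end{equation}

\begin{lem}\label{L:finite}
One has $2\le\dl\le\du$. Moreover, $\du<\infty$ if and only if $X$ has bounded turning.
\end{lem}

\begin{proof}
Lipschitz cutoffs give $({\rm cap}_2)$. If $({\rm cap}_\alpha)$ and $({\rm pi}_\beta)$ hold, apply the latter on $X$ to the cutoffs of a fixed small ball. This gives $1\lesssim r^{\alpha-\beta}$ as $r\to0$, so $\alpha\le\beta$.

Bounded turning implies $({\rm pi}_{2Q})$ by~\eqref{E:crude} and~\eqref{E:averages}. Conversely, assume $({\rm pi}_\beta)$, let $x\ne y$, and put $R=2d(x,y)$, $r=R/4$. Let $A$ be the set of points that can be reached from $x$ by steps shorter than $r$ inside $B(x,(\lambda+1)R)$. Then $J_{B(x,\lambda R)}(\mathbf 1_A,r)=0$. Since $\mathbf 1_A$ is locally constant on $B(x,R)$, it follows that $y\in A$. Apply the same argument to each step of the resulting chain, and iterate. The chains converge to a path from $x$ to $y$ of diameter $\lesssim d(x,y)$.
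\end{proof}

\subsection{Main result}

\begin{thm}\label{T:main}
Let $0<\beta_1<\dl$ and $\du<\beta_2<\infty$. There is a Dirichlet form $(\E,\F)$ on $L^2(X,\mu)$ such that:
\begin{enumerate}[label={\rm(\roman*)}]
\item for some positive continuous functions $W_N$ and some $t_N\to0$, the form $\E$ is the Mosco limit of
\[
\E_N(f)=\int_XW_N(x)\fint_{B(x,t_N)}|f(x)-f(y)|^2\,d\mu(y)\,d\mu(x);
\]
\item $(\E,\F)$ is strongly local and regular;
\item $(\E,\F)$ satisfies the Poincar\'e inequality~\eqref{E:PI} and the capacity bound~\eqref{E:Cap} for one and the same scale function, with exponents $(\beta_1,\beta_2)$.
\end{enumerate}
\end{thm}

\begin{remark}
Both thresholds are sharp by Theorem~\ref{T:converse}. On a space of bounded turning we therefore have
\[
\dl=\sup\beta_1,\qquad\du=\inf\beta_2,
\]
where $(\beta_1,\beta_2)$ ranges over the exponents of all Harnack forms on $L^2(X,\mu)$. The two extrema are approached simultaneously. We do not claim that they are attained, nor that the form in Theorem~\ref{T:main} is unique.
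\end{remark}

\begin{remark}\label{R:example}
The weights cannot be taken constant, even if $\dl=\du$. Let $X=[0,1]^2$ with Lebesgue measure and
\[
d(x,y)=\max\{|x_1-y_1|,\ \omega(|x_2-y_2|)\},\qquad\omega(t)=t\log(e/t).
\]
At resolution $r$, a ball of radius $R\le1$ is a rectangular grid with $\simeq R/r$ columns and $\lesssim(R/r)\log(eR/r)$ rows. The Poincar\'e inequality on a grid gives $\du\le2$, so $\dl=\du=2$. Consider a $\Gamma$-limit of $J_X(\cdot,r_N)/h_N$ with $r_N\to0$. If $r_N^2/h_N$ has a bounded subsequence, every Lipschitz function of $x_2$ has energy zero. Otherwise the Poincar\'e inequality along rows shows that every function of finite energy is independent of $x_1$. So the limit is never a Harnack form, although Harnack forms with exponents $(2-\eps,2+\eps)$ exist for all small $\eps>0$.
\end{remark}

For the rest of this section we assume, as we may, that $\beta_1>1$. We fix exponents
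\[
\beta_1<\alpha_1<\dl\le\du<\alpha_2<\gamma<\beta_2,\qquad\eps=\gamma-\alpha_2 .
\]
Then $({\rm cap}_{\alpha_1})$ and $({\rm pi}_{\alpha_2})$ hold, and $X$ has bounded turning. We use the same $\lambda$ in the last two properties.

\subsection{Preliminary: circuits in spaces of bounded turning}\label{SS:circuit}

We first construct, at any scale, a family of connected sets called \emph{hubs}. They link neighboring net points, and they come close to one another only two at a time.

\begin{lem}\label{L:circuit}
There are $M_0\ge1$, $0<\delta<1/50$ and $0<\rho<\delta/(12\lambda)$ with the following property. For every $r\in(0,1]$, with net $(x_i)$, there are compact connected sets $H_i\subset B(x_i,M_0r)$, a collection of pairs $e=\{i,j\}$ called \emph{bridges}, and points $z_e\in X$, such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\dist(H_i,H_j)\ge\rho r$ for $i\ne j$;
\item the balls $B(z_e,5\delta r)$ are pairwise disjoint; if $e=\{i,j\}$, then $B(z_e,\delta r/(12\lambda))$ meets $H_i$ and $H_j$, and $B(z_e,5\delta r)$ meets no other hub;
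\item each $i$ belongs to at most $M_0$ bridges, and any $i\sim j$ are joined by a chain of at most $M_0$ bridges;
\item each $H_i$ contains a point $o_i$ with $d(o_i,z_e)>4\delta r$ for all $e$.
\end{enumerate}
\end{lem}

\begin{proof}
We measure distances in units of $r$. Call a family of compact connected sets $(\sigma,\tau)$-\emph{good} if its members are at mutual distance at least $\sigma$ and every set of diameter at most $\tau$ meets at most two of them. We start with paths $H_i$ running from $x_i$ to their first exit from $B(x_i,1/4)$. This family is $(1/2,1/4)$-good. Hubs will only be enlarged. Let $\kappa>0$ be a parameter.

\smallskip\noindent\emph{Step 1: one enlargement.}
Suppose that the hubs are $(\sigma,\tau)$-good and are divided into two classes, with unions $A$ and $A'$. Let $P$ be a path from $A$ to $A'$ and put $b=\tau/(100\lambda^2)$. We claim that a hub $H$ of the first class and a hub $H'$ of the second can be enlarged so that $\dist(H,H')\le\kappa$ and the new family is $(\sigma',b/2)$-good, where $\sigma'=\min\{\sigma,b,\kappa\}/(2\lambda)$. Moreover, the added sets lie in the $\tau$-neighborhood of $P$, and $H,H'$ already meet that neighborhood.

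Assume first that some point of $P$ is within $10\lambda b$ of both $A$ and $A'$. Join the nearest points, which lie in hubs $H$ and $H'$, by a path of diameter at most $20\lambda^2b=\tau/5$. Add this path to $H$, up to its first point within $\kappa$ of $H'$. The closed $\tau/4$-neighborhood of the path has diameter at most $\tau$, so it meets no third hub. The claim follows in this case.

Otherwise $P$ has a subpath $P'$, from a point $v$ to a point $v'$, with
\[
\dist(P',A\cup A')=\dist(v,A)=\dist(v',A')=b,\qquad\dist(v,A'),\ \dist(v',A)>10\lambda b .
\]
Follow a path of diameter at most $\lambda b$ from $v$ to $A$ until it first comes within $\sigma'$ of a hub $H$. Continue to $H$ by a path of diameter at most $\lambda\sigma'\le\sigma/2$. The resulting path $T$ stays within $2\lambda b$ of $v$, and at distance at least $\sigma'$ from the hubs other than $H$. Construct $T'$ from $v'$ to a hub $H'\subset A'$ in the same way. Since $d(v,v')\ge9\lambda b$, we have $\dist(T,T')\ge5\lambda b$. Add $T'$ to $H'$. Add to $H$ the path $T$ and the part of $P'$ up to its first point within $\kappa$ of $T'$. The new hubs are $\sigma'$-separated.

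Let $D$ have diameter at most $b/2$. If $D$ meets $P'$, it meets no old hub, and hence no new hub other than $H,H'$. If $D$ meets $T$ but not $P'$, then it misses $T'$. Also $D\cup T$ has diameter at most $\tau$ and meets the old $H$, so $D$ meets at most one other hub. The same holds for $T'$. This proves the claim.

\smallskip\noindent\emph{Step 2: iteration.}
For each pair $i\sim j$ of distinct indices choose a path $P_{ij}$ from $x_i$ to $x_j$ of diameter at most $3\lambda$. By doubling, we can color these paths with boundedly many colors so that paths of the same color are at distance at least $5$. We treat one color at a time.

For a path $P_{ij}$, let the first class consist of $H_i$ alone. Apply Step 1, move $H'$ to the first class, and repeat until $H_j$ has been moved. Then $H_i$ and $H_j$ are joined by a chain of hubs with consecutive distances at most $\kappa$. We do this simultaneously for all paths of the current color. The sets added for different paths are at distance at least $3$, so they do not affect the conclusion of Step 1.

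Suppose that $H_k\subset B(x_k,M')$ for all $k$ when a color is begun. The only hubs involved for $P_{ij}$ are those that meet its $1$-neighborhood at that time. Their number, and so the number of repetitions, is bounded in terms of $M'$. At the end, $H_k\subset B(x_k,M'+3\lambda+2)$. By induction over the colors, the final family is $(\sigma_*,\tau_*)$-good. Here $\tau_*\in(0,1/4]$, the bound on the hub radii and the bound on the chain lengths depend neither on $r$ \emph{nor on $\kappa$}, and $\sigma_*>0$ does not depend on $r$.

\smallskip\noindent\emph{Step 3: conclusion.}
Take $\delta=\tau_*/20$, $\kappa=\delta/(24\lambda)$ and $\rho=\min\{\sigma_*,\kappa\}$. The bridges are the pairs $e=\{i,j\}$ with $\dist(H_i,H_j)\le\kappa$, and $z_e$ is a point of $H_i$ within $\kappa$ of $H_j$. If two balls $B(z_e,5\delta)$ intersected, their union would have diameter at most $\tau_*$ and would meet three hubs. Properties (a), (b) and (c) follow. Finally, $H_i$ is connected and has diameter at least $1/4$. So it is not covered by the disjoint closed balls of radius $4\delta$ about the $z_e$, which gives (d).
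\end{proof}

\subsection{Calibrated energies}

An \emph{energy of mesh $t$} is an expression
\[
\Q(f;U)=\int_UW(x)\fint_{B(x,5t)}|f(x)-f(y)|^2\,d\mu(y)\,d\mu(x),
\]
where the Borel weight $W$ is bounded away from $0$ and $\infty$. We write $\Q(f)=\Q(f;X)$, and $a\Q$ for the energy with weight $aW$. Put
\[
M=100\lambda M_0^2,\qquad S=L^{\gamma+2Q+1}.
\]
Here $L$, and $K_0$ below, are large constants. We choose $K_0$ first and $L$ afterwards. Until the end of Subsection~\ref{SS:step}, implicit constants depend only on the space and the fixed exponents. In particular they do not depend on $K_0$, $L$, the scale or the energy.

\begin{defn}\label{D:calibrated}
An energy $\Q$ of mesh at most $s$ is \emph{$K$-calibrated at scale $s$} if the following hold, with $B_p^*=B(y_p,Ms)$.
\begin{enumerate}
\item[(C)] There are Borel functions $\varphi_p\ge0$, vanishing outside $B_p^*$, with $\sum_p\varphi_p=1$ and $\Q(\varphi_p)\le K_0\mu_p$.
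\item[(P)] There are probability measures $m_p$ on $B_p^*$, with bounded densities with respect to $\mu$, such that for all $f\in L^2$ and all $q\sim p$, including $q=p$,
\[
\mu_p\iint|f(x)-f(y)|^2\,dm_p(x)\,dm_q(y)\le K\Q(f;B_p^*).
\]
\item[(S)] Every $f\in L^2$ can be written as $f=\sum_p(m_p(f)\varphi_p+f_p)$, where $f_p\in L^2$ vanishes outside $B_p^*$ and
\[
\Q(f_p)+\int_{Y_p}|f-m_p(f)|^2d\mu\le S\Q(f;B_p^*).
\]
\end{enumerate}
\end{defn}

Conditions (C) and (P) compare $\Q$ with the graph energy at scale $s$. Condition (S) allows us to cut and paste functions. It plays the role of the cutoff Sobolev inequality of~\cite{BB04} and of the blending lemma of~\cite{EB26}.

The energy of mesh $s$ and weight $1$ is $K_0$-calibrated at scale $s$ once $K_0$ and $L$ are large. Indeed, take $\varphi_p=\mathbf 1_{Y_p}$, $m_p=\mu|_{Y_p}/\mu_p$ and $f_p=(f-m_p(f))\varphi_p$, and use $\Q(g)\lesssim\|g\|_{L^2}^2$.

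Let $\Q$ be $K$-calibrated at scale $s$ and write $\Q_p(f)=\Q(f;Y_p)$. By bounded turning and doubling, there is $n_0\lesssim1$ such that every cell meeting $B(y_p,(M+7)s)$ has its index in $p^{[n_0]}$. In particular $\Q_p(f)$ only depends on the values of $f$ on these cells. For $f\in L^2$, decomposed as in (S), and a function $\sigma$ on the indices, define
\[
\sigma\star f=\sum_p\sigma_p\big(m_p(f)\varphi_p+f_p\big).
\]
This is linear in $\sigma$. It equals $\sigma_pf$ on $B(y_p,6s)$ if $\sigma$ is constant on $p^{[n_0]}$.

\begin{lem}
Let $f\in L^2$ and $u_p=m_p(f)$, and let $v,\sigma$ be functions on the indices. Then
\begin{align}
\mu_p\big(|\nabla u|_p^2+\Var_{m_p}f\big)&\lesssim K\sum_{q\in p^{[n_0]}}\Q_q(f),\label{E:restrict}\\
\Q_p\Big(\sum_qv_q\varphi_q\Big)&\lesssim K_0\mu_p\Big(\osc_{p^{[n_0]}}v\Big)^2,\label{E:extend}\\
\Q_p(\sigma\star f-\sigma_pf)&\lesssim\Big(\osc_{p^{[n_0]}}\sigma\Big)^2\sum_{q\in p^{[2n_0]}}\big(S\Q_q(f)+K_0\mu_qu_q^2\big).\label{E:star}
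\end{align}
\end{lem}

\begin{proof}
The first bound follows from (P) and Jensen's inequality. For the others, write
\[
\sum_qv_q\varphi_q=v_p+\sum_q(v_q-v_p)\varphi_q,\qquad\sigma\star f-\sigma_pf=\sum_q(\sigma_q-\sigma_p)(u_q\varphi_q+f_q).
\]
Only the boundedly many $q\in p^{[n_0]}$ contribute to $\Q_p$. Now apply (C) and (S).
\end{proof}

\subsection{Passing to the next scale}\label{SS:step}

The next proposition is the main step. It offers two choices. The first respects the desired exponents and loses a fixed factor in (P). The second uses a much larger weight and erases all earlier losses.

\begin{prop}\label{P:step}
If $K_0$ is large enough, the following holds for all sufficiently large $L$. Let $r\in(0,1]$, let $1\le K\le\log L$, and let $\Q$ be $K$-calibrated at scale $s=r/L$. For each $h\in\{L^\gamma,SL^\gamma\}$ there is a function $a\colon X\to[L^{\beta_1},h]$ such that $a\Q$ is $K'$-calibrated at scale $r$, where
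\[
K'=K_0^2K\quad\text{if }h=L^\gamma,\qquad\qquad K'=K_0\quad\text{if }h=SL^\gamma .
\]
Moreover, $\log a$ is $(C_L/r)$-Lipschitz, with $C_L$ independent of $r$ and $\Q$.
\end{prop}

\begin{proof}
Indices $p,q$ refer to the scale $s$, and $i,j,k$ to the scale $r$. We use the circuit of Lemma~\ref{L:circuit} at scale $r$ and put
\[
\ell=\lceil(\log L)^2\rceil,\qquad\mu_e=\mu(B(z_e,r)),\qquad N_i=\{x:\dist(x,H_i)\le\rho r/5\}.
\]
Note that $\mu_e\simeq\mu_i$ for $i\in e$. For large $L$ we have $2^\ell\ge h$ and $\ell\ge3n_0$, and $\ell^2s$ is negligible compared with $r/\ell$. The symbol $o(\cdot)$ refers to $L\to\infty$ with $K_0$ fixed, uniformly in everything else.

\medskip\noindent\emph{Step 1: cheap cutoff functions.}
Let $A\subset B(x,(M_0+1)r)$ and $r/\ell\lesssim b\le r$. There is $\eta\colon X\to[0,1]$, equal to $1$ on $A$ and to $0$ where $\dist(\cdot,A)\ge b$, with
\begin{equation}\label{E:cheap}
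\Q(\eta)\lesssim K_0\ell^{\alpha_1}L^{-\alpha_1}\mu(B(x,r))=o(L^{-\beta_1})\,\mu(B(x,r)).
\end{equation}
Indeed, take a maximal $b/10$-separated subset of $A$. Let $\chi$ be the maximum of the cutoffs that $({\rm cap}_{\alpha_1})$ provides for the balls of radius $b/5$ about its points, at the small scale $s'=(3n_0+2)s$. Then $J_X(\chi,s')\lesssim(s/b)^{\alpha_1}\mu(B(x,r))$, and $\eta=\sum_p\chi_{Y_p}\varphi_p$ satisfies~\eqref{E:cheap} by~\eqref{E:extend}.

Choose such functions $\xi_i$ for $A=N_i$, $b=\rho r/5$, and $\zeta_i$ for $A=B(x_i,r)$, $b=r$. The $\xi_i$ have disjoint supports and $\sum_k\zeta_k\ge1$. Hence
\begin{equation}\label{E:partition}
\chi_i=\xi_i+\Big(1-\sum_k\xi_k\Big)\frac{\zeta_i}{\sum_k\zeta_k}
\end{equation}
is a partition of unity, with $\chi_i=1$ on $N_i$ and $\chi_i=0$ outside $B(x_i,(M_0+2)r)$. Each $\chi_i$ is a Lipschitz function of boundedly many $\xi_k,\zeta_k$, so $\Q(\chi_i)=o(L^{-\beta_1})\mu_i$.

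\medskip\noindent\emph{Step 2: random wires along the hubs.}
For $z\in X$ let $\pi_z=\pi_{B(z,\rho r/(100\lambda))}$. For each bridge $e$ and $i\in e$, choose $z_{i,e}\in H_i\cap B(z_e,\delta r/(12\lambda))$. Since $H_i$ is connected, $o_i$ is joined to $z_{i,e}$ by a chain of boundedly many points of $H_i$ with steps shorter than $\rho r/(100\lambda)$. Applying~\eqref{E:dPI} along the chain, we get for every $u$
\[
|\pi_{o_i}(u)-\pi_{z_{i,e}}(u)|^2\lesssim\frac{L^{\alpha_2}}{\mu_i}\sum_{\dist(y_p,H_i)<\rho r/10}\ \sum_{q\sim p}\mu_p|u_p-u_q|^2 .
\]
By Hilbert space duality, there is a flow $I$ from $\pi_{o_i}$ to $\pi_{z_{i,e}}$, on the edges appearing in this sum, with $\sum I(p,q)^2/\mu_p\lesssim L^{\alpha_2}/\mu_i$. The two measures have disjoint supports. Decompose $I$ into simple paths and cycles, and discard the cycles. We obtain a probability measure $\mathbb P_{i,e}$ on a finite set of graph paths $\omega$, each of positive probability, which we call \emph{wires}. The initial vertex has law $\pi_{o_i}$, the final vertex has law $\pi_{z_{i,e}}$, and
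\begin{equation}\label{E:congestion}
\sum_p\frac{\mathbb P_{i,e}(p\in\omega)^2}{\mu_p}\lesssim\frac{L^{\alpha_2}}{\mu_i}.
\end{equation}

\medskip\noindent\emph{Step 3: stable terminals.}
We now select wires so that the conductance of a bridge does not rely on a small fraction of them. A \emph{configuration} consists of a nonempty set $\cL_{i,e}$ of wires of $\mathbb P_{i,e}$ for each pair $i\in e$, and of integers $n_i,n_e\in\{1,\dots,\ell\}$ for each hub and each bridge. Let $U_i$ be the set of vertices on the wires in $\bigcup_{e\ni i}\cL_{i,e}$, and put
\[
T_i=U_i^{[6\ell n_i]},\qquad Z_e(t)=\{p:d(y_p,z_e)<(1+t/\ell)\delta r\}.
\]
The cells of $T_i^{[\ell]}$ lie in $N_i$. The conductance of $e=\{i,j\}$ is
\[
c_e=\inf\Big\{\sum_{p\in Z_e(n_e)}\Q_p(f):\ f\in L^2,\ f=1\text{ on }\widehat T_i,\ f=0\text{ on }\widehat T_j\Big\}.
\]
It does not increase when sets of wires are reduced or integers are lowered.

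The function $\chi_i$ is admissible. Conversely, if $f$ is admissible, then $m_p(f)=1$ at the final vertices of the wires in $\cL_{i,e}$, and $m_p(f)=0$ at those of $\cL_{j,e}$. Let $\theta_i$ and $\theta_j$ be the masses of these two sets of vertices under $\pi_{z_{i,e}}$ and $\pi_{z_{j,e}}$. By~\eqref{E:dPI} on $B(z_e,\delta r/(6\lambda))$ and~\eqref{E:restrict},
\begin{equation}\label{E:range}
\theta_i\theta_jK^{-1}L^{-\alpha_2}\lesssim c_e/\mu_e=o(L^{-\beta_1}).
\end{equation}
We have $\theta_i\ge\mathbb P_{i,e}(\cL_{i,e})$, and also $\theta_i\gtrsim L^{-Q}$ by doubling. In particular $L^{-C_1}\le c_e/\mu_e\le1$ in every configuration, where $C_1=\alpha_2+2Q+1$.

Put $\nu=4M_0C_1/\eps$. Among the finitely many configurations, fix one that minimizes
\[
\sum_e\log c_e-\nu\sum_e\sum_{i\in e}\log\mathbb P_{i,e}(\cL_{i,e})-\sum_in_i-\sum_en_e .
\]
Changing one set of wires or one integer affects at most $M_0$ conductances, and so changes the first sum by at most $M_0C_1\log L$. Comparing with the set of all wires, or with the value $\ell$, gives
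\begin{equation}\label{E:mass}
\mathbb P_{i,e}(\cL_{i,e})\ge L^{-\eps/4},\qquad n_i,\ n_e\ge\ell-M_0C_1\log L\ge2 .
\end{equation}
By~\eqref{E:range}, the numbers $t_e=\mu_e/c_e$ therefore satisfy
\begin{equation}\label{E:te}
L^{\beta_1}\le t_e\le L^\gamma .
\end{equation}

Minimality has one more consequence. Fix $e=\{i,j\}$. Replace each set of wires belonging to $i$ or $j$ by a subset of at least half its probability, and lower $n_i,n_j,n_e$ by $1$. No conductance increases. Hence the new conductance $c_e'$ of $e$ satisfies
\begin{equation}\label{E:stable}
c_e'\ge2^{-2M_0\nu}\exp(-3)\,c_e\gtrsim c_e .
\end{equation}

\medskip\noindent\emph{Step 4: the weight.}
Let
\[
D_i=U_i^{[6\ell n_i-2\ell]}\cup\{p:d(y_p,o_i)<\rho r/10\},\qquad D=\bigcup_iD_i,\qquad Z_e=Z_e(n_e-\tfrac12),
\]
and define
\[
a_p=\max\Big\{L^{\beta_1},\ h\,2^{-d_G(p,D)},\ \max_et_e2^{-d_G(p,Z_e)}\Big\}.
\]
Then $L^{\beta_1}\le a_p\le h$, and $a_p\le2a_q$ for $p\sim q$. Moreover:
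\begin{itemize}
\item $a_p=h$ on $D$, and $a_p\ge t_e$ on $Z_e$;
\item $a_p\le t_e$ on $Z_e^{[\ell]}\setminus D^{[\ell]}$;
\item $a_p=L^{\beta_1}$ outside $D^{[\ell]}\cup\bigcup_eZ_e^{[\ell]}$.
\end{itemize}
Take a $(C/s)$-Lipschitz partition of unity $(\psi_p)$ subordinate to the balls $B(y_p,2s)$, and set $\log a=\sum_p\psi_p\log a_p$. Then $a$ has the required range and regularity, and $a_p/2\le a\le2a_p$ on $Y_p$. Thus $(a\Q)(f;Y_p)\simeq a_p\Q_p(f)$.

\medskip\noindent\emph{Step 5: proof of {\rm(C)}.}
For $e=\{i,j\}$ choose an admissible function $g_{i,e}$ for $c_e$, with values in $[0,1]$ and energy at most $2c_e$ on $Z_e(n_e)$. Put $g_{j,e}=1-g_{i,e}$. By Step 1, choose $\eta_e$ satisfying~\eqref{E:cheap}, equal to $1$ on the ball about $z_e$ of radius $(1+(n_e-\frac3{10})/\ell)\delta r$, and vanishing outside the ball of radius $(1+(n_e-\frac1{10})/\ell)\delta r$. Define
\[
\varphi_i'=\Big(1-\sum_e\eta_e\Big)\chi_i+\sum_{e\ni i}\eta_e\,g_{i,e}.
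\]
These functions form a partition of unity, and $\varphi_i'$ vanishes outside $B(x_i,(M_0+2)r)$. For $|f|,|g|\le1$ one has $\Q_p(fg)\le2\Q_p(f)+2\Q_p(g)$. Also $\Q_p(\eta_eg_{i,e})=0$ for $p\notin Z_e(n_e)$. So \eqref{E:cheap} and~\eqref{E:range} give $\Q(\varphi_i')=o(L^{-\beta_1})\mu_i$.

By Lemma~\ref{L:circuit}(b) and (d), $\varphi_k'=1$ on $\widehat T_k$ and on $B(o_k,\rho r/5)$. Hence $\Q_p(\varphi_i')=0$ for all $i$ and all $p\in D^{[\ell]}$. If $p\in Z_e^{[\ell]}$, then $\Q_p(\varphi_i')$ equals $\Q_p(g_{i,e})$ for $i\in e$, and $0$ for $i\notin e$. Therefore
\[
\sum_pa_p\Q_p(\varphi_i')\le L^{\beta_1}\Q(\varphi_i')+\sum_{e\ni i}2t_ec_e\lesssim\mu_i .
\]
For large $L$ the constant does not depend on $K_0$. So (C) holds if $K_0$ is large enough.

\medskip\noindent\emph{Step 6: proof of {\rm(P)}.}
Define $m_i'=\sum_p\pi_{o_i}(p)\,m_p$. Let $f\in L^2$, $u_p=m_p(f)$, and
\[
E=\frac1{\mu_i}\sum_{y_p\in B(x_i,4M_0r)}a_p\Q_p(f).
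\]
Since $a_p=h\ge L^{\alpha_2+\eps}$ on $D_i$, the bounds \eqref{E:dPI} and~\eqref{E:restrict} give
\begin{equation}\label{E:root}
\Var_{m_i'}f=\Var_{\pi_{o_i}}u+\sum_p\pi_{o_i}(p)\Var_{m_p}f\lesssim KL^{-\eps}E .
\end{equation}
We claim that for every bridge $e=\{i,j\}$,
\begin{equation}\label{E:bridge}
|m_i'(f)-m_j'(f)|^2\lesssim
\begin{cases}K_0KE&\text{if }h=L^\gamma,\\ E&\text{if }h=SL^\gamma.\end{cases}
\end{equation}
Together with~\eqref{E:root} and Lemma~\ref{L:circuit}(c), this proves (P) with constant $K'$ if $K_0$ is large enough.

There is nothing to prove if the left side of~\eqref{E:bridge} is at most $E$. After an affine change of $f$, we may thus assume that $m_i'(f)=1$, $m_j'(f)=0$ and $E\le1$.

We first show that $u$ is almost constant near most wires. Let $e'$ be any bridge containing $i$, and write $\mathbb P=\mathbb P_{i,e'}$ and $n=6\ell n_i-3\ell$. For a wire $\omega$ with initial vertex $\omega_0$, the set $\omega^{[n]}$ is connected in the graph, so
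\[
\Delta(\omega):=\max_{p\in\omega^{[n]}}|u_p-1|\le|u_{\omega_0}-1|+\sum_{p\in\omega^{[n]}}|\nabla u|_p .
\]
Since $\mathbb P(p\in\omega^{[n]})\le\sum_{q\in p^{[n]}}\mathbb P(q\in\omega)$ and $n\le6\ell^2$, doubling and~\eqref{E:congestion} give
\[
\sum_p\frac{\mathbb P(p\in\omega^{[n]})^2}{\mu_p}\lesssim\ell^{6Q}\frac{L^{\alpha_2}}{\mu_i}.
\]
On the other hand $U_i^{[n+n_0]}\subset D_i$, so $\sum_{p\in U_i^{[n]}}\mu_p|\nabla u|_p^2\lesssim K\mu_i/h$ by~\eqref{E:restrict}. The Cauchy-Schwarz inequality and~\eqref{E:root} now yield
\[
\int_{\cL_{i,e'}}\Delta\,d\mathbb P\lesssim\ell^{3Q}K^{1/2}L^{-\eps/2}=o(L^{-\eps/4}).
\]
By~\eqref{E:mass} and Markov's inequality, the wires with $\Delta\le1/3$ carry at least half of the probability of $\cL_{i,e'}$. Keep only these wires, for every $e'\ni i$. Do the same for $j$, with $|u_p|$ in place of $|u_p-1|$, and lower $n_i,n_j,n_e$ by $1$. Denote the resulting sets by $U_k'$ and $T_k'$, for $k\in\{i,j\}$. In terms of the original integers,
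\[
T_k'=(U_k')^{[6\ell n_k-6\ell]}\subset G_k:=(U_k')^{[6\ell n_k-3\ell]},\qquad u\ge\tfrac23\text{ on }G_i,\qquad u\le\tfrac13\text{ on }G_j .
\]
By~\eqref{E:stable}, every $F\in L^2$ equal to $1$ on $\widehat{T_i'}$ and to $0$ on $\widehat{T_j'}$ satisfies
\begin{equation}\label{E:test}
c_e\lesssim\sum_{p\in Z_e(n_e-1)}\Q_p(F).
\end{equation}
Also, since $a_p\ge t_e=\mu_e/c_e$ on $Z_e$,
\begin{equation}\label{E:zone}
\sum_{p\in Z_e}\Q_p(f)\lesssim c_eE .
\end{equation}
Let $\tau(t)=\min\{1,(3t-1)_+\}$.

If $h=L^\gamma$, take $F=\sum_p\tau(u_p)\varphi_p$ in~\eqref{E:test}. By \eqref{E:extend}, \eqref{E:restrict} and~\eqref{E:zone}, the right side is $\lesssim K_0Kc_eE$. This proves the first case of~\eqref{E:bridge}.

If $h=SL^\gamma$, let $\sigma^k$ be the indicator function of $(T_k')^{[\ell]}$ and take
\[
F=\tau(f)-\sigma^j\star\tau(f)+\sigma^i\star(1-\tau(f)).
\]
This function has the required values on $\widehat{T_i'}$ and $\widehat{T_j'}$. For $q\in G_j$ we have $0\le\tau(f)\le3|f-u_q|$, and so $m_q(\tau(f))^2\le9\Var_{m_q}f$. By~\eqref{E:star}, \eqref{E:restrict} and~\eqref{E:te},
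\[
\Q\big(\sigma^j\star\tau(f)\big)\lesssim(S+K_0K)\sum_{q\in D_j}\Q_q(f)\lesssim\frac Sh\,\mu_iE=L^{-\gamma}\mu_iE\lesssim c_eE .
\]
The term with $\sigma^i$ is estimated in the same way. With~\eqref{E:test} and~\eqref{E:zone} we get $c_e\lesssim c_eE$. This is the second case of~\eqref{E:bridge}.

\medskip\noindent\emph{Step 7: proof of {\rm(S)}.}
Let $(\vartheta^i)$ be the partition of unity~\eqref{E:partition} built from $(C/r)$-Lipschitz functions $\xi_i,\zeta_i$, and evaluated at the points $y_p$. Then $\osc_{p^{[n_0]}}\vartheta^i\lesssim1/L$. This oscillation vanishes for $p\in D^{[\ell]}$, so it is nonzero only where $a_p\le L^\gamma$. Given $f\in L^2$, put
\[
g=f-\sum_km_k'(f)\varphi_k',\qquad f_i'=\vartheta^i\star g,\qquad A=(a\Q)(f;B(x_i,Mr)).
\]
Then $\sum_if_i'=g$, and $f_i'$ vanishes outside $B(x_i,(M_0+3)r)$. Let $V$ be the set of $q$ with $y_q\in B(x_i,(M_0+4)r)$. By our choice of $M$, all the balls used below lie in $B(x_i,Mr)$.

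Properties (C) and (P) at scale $r$, which have already been proved, give
\[
\sum_{q\in V}a_q\Q_q(g)\lesssim K_0K'A .
\]
For $q\in V$, both $m_q(g)$ and $u_q-m_i'(f)$ are differences between $u_q=m_q(f)$ and an average of values $u_p$ with $y_p\in B(x_i,(3M_0+8)r)$. By~\eqref{E:crude}, \eqref{E:restrict} and $a\ge1$,
\[
\mu_i\big(m_q(g)^2+|u_q-m_i'(f)|^2\big)\lesssim KL^{2Q}A .
\]
Multiply~\eqref{E:star} by $a_p$ and sum over $p$. Since $a_p\simeq a_q$ for $q\in p^{[2n_0]}$, we obtain
\[
(a\Q)(f_i')\lesssim\big[(1+SL^{-2})K_0K'+K_0KL^{\gamma+2Q}\big]A=o(S)\,A .
\]
Finally, (S) at scale $s$ and $a\ge L^{\beta_1}$ give
\[
\int_{X_i}|f-m_i'(f)|^2d\mu\lesssim\sum_{q\in V}\Big(\int_{Y_q}|f-u_q|^2d\mu+\mu_q|u_q-m_i'(f)|^2\Big)\lesssim(SL^{-\beta_1}+KL^{2Q})A=o(S)\,A .
\]
So (S) holds at scale $r$, with the same constant $S$, when $L$ is large.
\end{proof}

\subsection{Mosco convergence}\label{SS:Mosco}

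Fix $K_0$ as above, and then an integer $n_*\ge(\gamma+2Q+1)/(\beta_2-\gamma)$. Next fix $L$ so large that Proposition~\ref{P:step} applies and $K_0^{2n_*}\le\log L$. From now on, implicit constants may depend on these choices. Put $r_k=L^{-k}$.

For $N\ge1$ let $\Q_N^N$ be the energy of mesh $r_N$ and weight $1$. For $k=N,N-1,\dots,1$ define $\Q_{k-1}^N=a_k^N\Q_k^N$ by Proposition~\ref{P:step}, with
\[
h=SL^\gamma\quad\text{if }n_*\text{ divides }k,\qquad\qquad h=L^\gamma\quad\text{otherwise}.
\]
At most $n_*-1$ steps of the latter kind occur in a row. Hence the proposition always applies, and every $\Q_k^N$ is $K_0^{2n_*}$-calibrated at scale $r_k$. Set $\E_N=\Q_0^N$. This is the form in Theorem~\ref{T:main}(i), with $W_N=a_1^N\cdots a_N^N$ and $t_N=5r_N$.

By the Arzel\`a-Ascoli theorem and Subsection~\ref{SS:Gamma}, we may restrict $N$ to a subsequence along which $a_k^N\to a_k$ uniformly for each $k$, and $\E_N$ $\Gamma$-converges to a closed Markovian form $(\E,\F)$. Clearly $\E(1)=0$. Let $w_0=1$, $w_k=a_1\cdots a_k$, and
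\[
\Psi(x,r)=1/w_k(x)\quad\text{for }r_{k+1}<r\le r_k,\qquad\qquad\Psi(x,r)=r^{\beta_1}\quad\text{for }r>1 .
\]
For $n\ge k$, the choice of $n_*$ gives
\[
L^{\beta_1(n-k)}\le w_n/w_k\le L^{\gamma(n-k)}S^{1+(n-k)/n_*}\le SL^{\beta_2(n-k)} .
\]
If $d(x,y)\lesssim r_k$, then $|\log w_k(x)-\log w_k(y)|\lesssim\sum_{n\le k}r_k/r_n\lesssim1$. So $\Psi$ is a scale function with exponents $(\beta_1,\beta_2)$.

For each $k$ and all $N$ large enough depending on $k$, we have
\begin{equation}\label{E:level}
\E_N(f;U)\simeq\frac{\Q_k^N(f;U)}{\Psi(x,r_k)}\qquad\text{for }U\subset B(x,Cr_k),
\end{equation}
with constants that depend on $C$ but not on $k$ or $N$.

\begin{lem}\label{L:uniform}
There is $\Lambda_0\ge1$ such that the following hold for each $R>0$ and $n\ge1$, all sufficiently large $N$, and all balls $B=B(x,R)$.
\begin{enumerate}[label={\rm(\alph*)}]
\item For $f\in L^2$ one has $\int_B|f-f_B|^2d\mu\lesssim\Psi(x,R)\,\E_N(f;B(x,\Lambda_0R))$.
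\item There is $\zeta_N\colon X\to[0,1]$, equal to $1$ on $B$ and to $0$ outside $B(x,2R)$, with $\E_N(\zeta_N)\le C_n\mu(B)/\Psi(x,R)$. It oscillates by at most $1/n$ on sets of diameter less than $R/(2n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take the least $k\ge0$ with $r_k\le R$. Boundedly many cells at scale $r_k$ meet $B$, and they are joined by graph paths of bounded length. Apply (P) and the second term of (S) for $\Q_k^N$, and then~\eqref{E:level}.

(b) If $R>1$, take $\zeta_N=1$. Otherwise take the least $k$ with $2Mr_k\le R/(2n)$. For $0\le l<n$, let $\eta_l$ be the sum of the functions $\varphi_p$ of $\Q_k^N$ for which $B_p^*$ meets $B(x,(1+l/n)R)$. It equals $1$ on that ball and $0$ outside $B(x,(1+(l+\frac12)/n)R)$. On a set of diameter less than $R/(2n)$, at most one $\eta_l$ is nonconstant. By (C) and~\eqref{E:level}, $\zeta_N=\frac1n\sum_l\eta_l$ is as required.
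\end{proof}

Summing (a) over the net at a fixed scale $s$ gives, for large $N$ and $u_p=f_{Y_p}$,
\begin{equation}\label{E:summed}
\sum_p\frac1{\Psi(y_p,s)}\Big(\int_{Y_p}|f-u_p|^2d\mu+\mu_p|\nabla u|_p^2\Big)\lesssim\E_N(f).
\end{equation}
Using a recovery sequence, we see that the same bound holds with $\E(f)$ on the right.

\begin{cor}\label{C:Mosco}
Every sequence $(f_N)$ with $\sup_N(\|f_N\|_{L^2}+\E_N(f_N))<\infty$ is relatively compact in $L^2$. Consequently $\E_N$ Mosco converges to $\E$.
\end{cor}

\begin{proof}
Since $\Psi(\cdot,s)\lesssim s^{\beta_1}$, by~\eqref{E:summed} all but finitely many $f_N$ lie within $Cs^{\beta_1/2}$ of a bounded subset of the span of the $\mathbf 1_{Y_p}$. As $s$ is arbitrary, the sequence is totally bounded. So a weakly convergent subsequence with bounded energies converges strongly.
\end{proof}

\subsection{Regularity and capacity bounds}

The cutoff functions obtained so far need not be continuous. We remove their jumps by an iteration. For $f\in L^\infty$ let $\omega_f(t)$ be the supremum of the essential oscillations of $f$ on balls of radius $t$, and put $[f]=\lim_{t\to0}\omega_f(t)$. This is a seminorm with $[f]\le2\|f\|_\infty$, and it vanishes exactly when $f$ has a continuous version. We equip $\F$ with the Hilbert norm $\|f\|_\F^2=\|f\|_{L^2}^2+\E(f)$.

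\begin{prop}\label{P:regular}
The form $(\E,\F)$ is a regular Dirichlet form and satisfies~\eqref{E:Cap}.
\end{prop}

\begin{proof}
\emph{Step 1: smoothing operators.} Fix $n$. At a scale $s$, let $\zeta_{p,N}$ be the cutoffs of Lemma~\ref{L:uniform}(b) for the balls $B(y_p,s)$, and put $\psi_{p,N}=\zeta_{p,N}/\sum_q\zeta_{q,N}$. By Corollary~\ref{C:Mosco}, these converge along a subsequence to a partition of unity $\psi_p\in\F$. We have $\psi_p=0$ outside $B(y_p,2s)$, and $[\psi_p]\le C/n$ with $C$ independent of $n$ and $s$. Let $R_sf=\sum_pu_p\psi_p$, where $u_p=f_{Y_p}$. Arguing as for~\eqref{E:extend} and using~\eqref{E:summed}, we get for $f\in\F$
\[
\E(R_sf)\le\liminf_N\E_N\Big(\sum_pu_p\psi_{p,N}\Big)\le C_n\sum_p\frac{\mu_p|\nabla u|_p^2}{\Psi(y_p,s)}\le C_n'\E(f),
\]
the lower limit being taken along that subsequence. Also $R_sf\to f$ in $L^2$ as $s\to0$, by~\eqref{E:summed}. Hence $R_sf\to f$ weakly in $\F$. For every $f\in L^\infty$ we have $R_sf\in\F$ and, if $n$ is fixed large enough,
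\begin{equation}\label{E:jump}
\|R_sf-f\|_\infty\le\omega_f(5s),\qquad[R_sf]\le\tfrac14\omega_f(5s).
\end{equation}

\emph{Step 2: removing jumps.} Let $f\in\F\cap L^\infty$ with $[f]>0$. For small $s$ we have $\omega_f(5s)\le2[f]$. By Mazur's lemma, there is a convex combination $f'$ of the corresponding $R_sf$ that is arbitrarily close to $f$ in $\F$. By~\eqref{E:jump}, $\|f'-f\|_\infty\le2[f]$ and $[f']\le[f]/2$. Iterate with summable errors in $\F$, stopping if the seminorm vanishes. For every $\eta>0$ we obtain $f^*$ with
\begin{equation}\label{E:continuous}
f^*\in\F\cap C(X),\qquad\|f^*-f\|_\F\le\eta,\qquad\|f^*-f\|_\infty\le4[f].
\end{equation}

\emph{Step 3: conclusion.} Bounded functions are dense in $\F$ by the Markov property, so $\F\cap C(X)$ is dense in $\F$. If $f\in C(X)$, then $(R_sf)^*\to f$ uniformly, by \eqref{E:jump} and~\eqref{E:continuous}. Thus $(\E,\F)$ is densely defined and regular. Finally, let $\zeta$ be a limit point of the cutoffs in Lemma~\ref{L:uniform}(b) with $n=12$. Then $\|\zeta^*-\zeta\|_\infty\le1/3$, so $\min\{1,(3\zeta^*-1)_+\}$ satisfies~\eqref{E:Cap} when $\eta$ is small.
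\end{proof}

\subsection{Strong locality and the Poincar\'e inequality for the energy measures}\label{SS:local}

\begin{lem}\label{L:recovery}
Let $f\in\F$ be equal to a constant $c$ on an open set $U$, and let $A\subset U$ be compact. Then $f$ has a recovery sequence that equals $c$ on a fixed neighborhood of $A$.
\end{lem}

\begin{proof}
We may assume $c=0$. Take any recovery sequence $(f_N)$, and a Lipschitz function $\chi\colon X\to[0,1]$ equal to $0$ near $A$ and to $1$ near $X\setminus U$. Constants in this proof may depend on $\chi$. For large $k$, use the calibration of $\Q_k^N$ at scale $r_k$ and set
\[
g_{k,N}=\sigma\star f_N,\qquad\sigma_p=\chi(y_p).
\]
These functions vanish on a neighborhood of $A$ that does not depend on $k$ or $N$. Write $\Psi_p=\Psi(y_p,r_k)$. By (S) and~\eqref{E:level},
\begin{equation}\label{E:small}
\mu_p\,m_p(f_N)^2\lesssim\Psi_p\,\E_N(f_N;B_p^*)+\int_{Y_p}f_N^2\,d\mu ,
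\end{equation}
and the last term tends to $0$ as $N\to\infty$ if $Y_p\subset U$. The oscillation of $\sigma$ on $p^{[n_0]}$ is $\lesssim r_k$, and it vanishes unless all cells of $p^{[2n_0]}$ lie in $U$. So \eqref{E:star}, \eqref{E:small} and Minkowski's inequality give
\[
\limsup_N\E_N(g_{k,N})^{1/2}\le(1+Cr_k)\,\E(f)^{1/2}.
\]

Next,
\[
g_{k,N}-f_N=\sum_p(\sigma_p-1)\big(m_p(f_N)\varphi_p+(f_N)_p\big),
\]
and only indices with $Y_p\subset U$ contribute. Since $X$ is connected, $(f_N)_p$ vanishes on a ball of radius $r_k$ contained in $B(y_p,(M+2)r_k)$. Lemma~\ref{L:uniform}(a) and (S) therefore give $\|(f_N)_p\|_{L^2}^2\lesssim\Psi_p\,\E_N(f_N;B_p^*)$. With~\eqref{E:small} and bounded overlap we obtain
\[
\limsup_N\|g_{k,N}-f_N\|_{L^2}^2\lesssim r_k^{\beta_1}\E(f).
\]
Hence $g_{k(N),N}$ is a recovery sequence if $k(N)\to\infty$ slowly enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
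By Corollary~\ref{C:Mosco} and Proposition~\ref{P:regular}, it remains to prove strong locality and~\eqref{E:PI}.

Let $f,g\in\F$, with $f$ constant on an open set $U$ containing the support of $g$. Write $X=A\cup A'$, with compact sets $A\subset U$ and $A'$ disjoint from the support of $g$. By Lemma~\ref{L:recovery} there are recovery sequences with $f_N$ constant on a fixed neighborhood of $A$ and $g_N=0$ on a fixed neighborhood of $A'$. Then $\E_N(f_N,g_N)=0$ for large $N$, and $\E(f,g)=0$ by~\eqref{E:bilinear}. So $\E$ is strongly local.

By regularity it suffices to prove~\eqref{E:PI} for $f\in\F\cap C(X)$. Let $B'=B(x,\Lambda_0R)$, and let $\phi$ be the function that~\eqref{E:Cap} provides for $B(x,2\Lambda_0R)$. By Lemma~\ref{L:recovery} and truncation, there are uniformly bounded recovery sequences $(f_N)$ and $(\phi_N)$ for $f$ and $\phi$, with $\phi_N\ge0$ and $\phi_N=1$ on $B'$. A direct computation gives
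\begin{align*}
\E_N(\phi_Nf_N,f_N)-\tfrac12\E_N(\phi_N,f_N^2)
&=\int_XW_N(y)\fint_{B(y,t_N)}\frac{\phi_N(y)+\phi_N(z)}2\,|f_N(y)-f_N(z)|^2\,d\mu(z)\,d\mu(y)\\
&\ge\tfrac12\E_N(f_N;B').
\end{align*}
The functions $\phi_Nf_N$ and $f_N^2$ have bounded energies and converge to $\phi f$ and $f^2$. By~\eqref{E:bilinear} and~\eqref{E:Gamma}, the left side tends to $\int\phi\,d\Gamma(f)\le\Gamma(f)(B(x,4\Lambda_0R))$. Applying Lemma~\ref{L:uniform}(a) to $f_N$ and letting $N\to\infty$, we obtain~\eqref{E:PI} with $\Lambda=4\Lambda_0$.
\end{proof}

\section{Sharpness of the exponents and heat kernel estimates}\label{S:converse}

\subsection{A converse to Theorem~\ref{T:main}}

The converse follows from the usual discrete convolution argument, as used for instance in~\cite{AB23}.

\begin{thm}\label{T:converse}
If $L^2(X,\mu)$ carries a Harnack form with exponents $(\beta_1,\beta_2)$, then $({\rm cap}_{\beta_1})$ and $({\rm pi}_{\beta_2})$ hold. In particular $\beta_1\le\dl$, $\du\le\beta_2$, and $X$ has bounded turning.
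\end{thm}

\begin{proof}
Both conditions are trivial for $r>1$. Let $r\le\min\{R,1\}$ and use the net at scale $s=r/5$. For $f\in\F$, doubling and~\eqref{E:PI} give
\begin{equation}\label{E:upper}
J_{Y_p}(f,r)\lesssim\int_{B(y_p,2r)}|f-f_{B(y_p,2r)}|^2d\mu\lesssim\Psi(y_p,r)\,\Gamma(f)(B(y_p,2\Lambda r)).
\end{equation}
Apply this to the function $\zeta$ in~\eqref{E:Cap}. Only the $y_p\in B(x,4R)$ contribute, and for them $\Psi(y_p,r)\lesssim(r/R)^{\beta_1}\Psi(x,R)$. Summing over $p$ gives $({\rm cap}_{\beta_1})$.

Let $\zeta_p$ be given by~\eqref{E:Cap} for $B(y_p,s)$, and put $\psi_p=\zeta_p/\sum_q\zeta_q$. For $f\in L^2$ let $g=\sum_pf_{Y_p}\psi_p\in\F$. By strong locality and~\eqref{E:averages},
\begin{equation}\label{E:lower}
\int_{Y_p}|f-g|^2d\mu+\Psi(y_p,r)\,\Gamma(g)(B(y_p,s))\lesssim J_{Y_p}(f,r).
\end{equation}
Apply~\eqref{E:PI} to $g$ on $B(x,R)$, and use $\Psi(x,R)\lesssim(R/r)^{\beta_2}\Psi(y_p,r)$ for $y_p\in B(x,2\Lambda R)$. This gives $({\rm pi}_{\beta_2})$.
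\end{proof}

\subsection{Sub-Gaussian heat kernel estimates}\label{SS:HKE}

We finish by absorbing the scale function into the metric. The measure is unchanged, and the distortion of the metric is controlled by the ratio $\dl/\du$.

\begin{cor}\label{C:HKE}
Let $\du<\beta<\infty$ and $0<\kappa<\dl/\beta$. There are a metric $\theta$ on $X$ and a strongly local regular Dirichlet form $(\E,\F)$ on $L^2(X,\mu)$ such that:
\begin{enumerate}[label={\rm(\roman*)}]
\item $d\lesssim\theta\lesssim d^\kappa$, and $\theta(x,y)\lesssim\max\{t,t^\kappa\}\,\theta(x,z)$ whenever $d(x,y)\le t\,d(x,z)$;
\item on $(X,\theta,\mu)$, the form satisfies the parabolic Harnack inequality and the heat kernel estimates~\eqref{E:HKE} with walk dimension $\beta$;
\item $\F$ is the Korevaar-Schoen space $KS^{\beta/2,2}(X,\theta,\mu)$. More precisely, with $J^\theta$ defined by $\theta$-balls,
\[
\E(f)\simeq\sup_{r>0}r^{-\beta}J_X^\theta(f,r)\simeq\liminf_{r\to0}r^{-\beta}J_X^\theta(f,r),\qquad f\in L^2(X,\mu).
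\]
\end{enumerate}
If $\dl=\du<\infty$, then $\kappa$ can be taken arbitrarily close to $1$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:main} with $(\beta_1,\beta_2)=(\kappa\beta,\beta)$. For $x\ne y$ put
\[
\varrho(x,y)=\big(\Psi(x,d(x,y))+\Psi(y,d(x,y))\big)^{1/\beta}.
\]
Let $\theta(x,y)$ be the infimum of $\sum_l\varrho(v_l,v_{l+1})$ over finite chains from $x$ to $y$, and $\theta(x,x)=0$. Put $R=d(x,y)$. For a step of a chain with $v_l\in B(x,R)$, the upper exponent in~\eqref{E:scale} gives
\[
\varrho(v_l,v_{l+1})\gtrsim\Psi(x,R)^{1/\beta}\min\{1,d(v_l,v_{l+1})/R\}.
\]
Summing up to the first exit from $B(x,R)$ shows that $\theta(x,y)^\beta\simeq\Psi(x,d(x,y))$. So $\theta$ is a metric, and (i) follows from~\eqref{E:scale}.

Given $x$ and $t>0$, choose $r$ with $\Psi(x,r)\simeq t^\beta$. Then $B(x,cr)\subset B_\theta(x,t)\subset B(x,Cr)$. Hence $\mu$ is doubling for $\theta$, and \eqref{E:PI} holds for $\theta$-balls with the scale function $t^\beta$. To get~\eqref{E:Cap}, cover $B_\theta(x,t)$ by boundedly many $d$-balls of radius $c'r$ whose doubles lie in $B_\theta(x,2t)$, and take the maximum of their cutoffs. Theorem~\ref{T:EB} now gives (ii).

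Finally, sum \eqref{E:upper} and~\eqref{E:lower} over $p$ in the space $(X,\theta,\mu)$. The first gives $J_X^\theta(f,r)\lesssim r^\beta\E(f)$. The second gives functions $g\in\F$ with $\|f-g\|_{L^2}^2+r^\beta\E(g)\lesssim J_X^\theta(f,r)$. Assertion (iii) follows from the lower semicontinuity of $\E$.
\end{proof}

\end{document}
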